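\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\ch#1{{\rm\bf H}_{\mathbb C}^{#1}}
\def\pu#1{{\rm PU}(#1,1)}
\def\so{{\rm SO}(2,1)}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\D{\mathcal D}
\def\eps{\varepsilon}
\def\herm#1{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newenvironment{proof}{\noindent{\sc Proof}:}{{\hfill\rule{1mm}{3mm}}\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]

\title{Universality of the moduli spaces of convex cocompact complex hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\D(\Gamma)$ be the space of conjugacy classes of faithful convex
cocompact representations of a group $\Gamma$ in $\pu2$. We prove that every
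compact real algebraic set $X$ defined over $\Q$ is a retract of $\D(\Gamma)$ for
some torsion-free $\Gamma$, in such a way that along $X$ the space $\D(\Gamma)$
is locally $X\times\R^d$. Hence these moduli spaces have arbitrary singularities,
retract onto arbitrary finite complexes, and can have components containing no
subgroup of a lattice. The proof uses Toledo's rigidity theorem to confine
prescribed quadruples of limit points to $\R$-circles.
\end{abstract}

\quad {\sl MSC:} 22E40; 20H10; 32G07; 57S30; 14P05

\quad {\sl Keywords:} Complex hyperbolic space; Convex cocompact group; Moduli
space; Universality.

\section*{Introduction}

A central aim of complex hyperbolic geometry is to describe the moduli spaces of
discrete groups. For a finitely generated group $\Gamma$, let $\D_n(\Gamma)$ be
the space of faithful convex cocompact representations $\Gamma\to\pu n$ modulo
conjugation, and put $\D(\Gamma)=\D_2(\Gamma)$. If $\Gamma$ is torsion-free,
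$\D(\Gamma)$ parametrizes the marked convex cocompact complex hyperbolic surfaces
(of real dimension four) with fundamental group $\Gamma$.

The model for this problem is the theory of Ahlfors, Bers, Kra, Marden and Maskit
in real hyperbolic $3$-space. There, for a torsion-free non-elementary group,
each component of the corresponding space is a complex manifold covered by a
Teichm\"uller space, see \cite{CM}. In particular, it is smooth and aspherical.
Moreover, by a theorem of Brooks \cite{Br}, the groups contained in cocompact
lattices are dense in it.

In the complex hyperbolic plane the problem has been approached through
invariants of boundary points. Parker and Platis \cite{PP} built Fenchel--Nielsen
coordinates for surface groups from cross-ratios of fixed points. The space of
quadruples in $\partial\ch2$ underlying such coordinates was studied by Falbel
and Platis \cite{FP}. Cunha and Gusevskii \cite{CG1} determined it by means of
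the Gram matrix, found its singular set, and described the locus of
{\sl $\R$-plane} quadruples, those which lie on an $\R$-circle. They treated any
number of points in \cite{CG2}. Singular points also occur in representation
varieties of surface groups, at the $\C$-Fuchsian representations, where they are
quadratic, see Goldman and Millson \cite{GM}.

We show that for general $\Gamma$ nothing like the three-dimensional picture
survives. Our main result is the following.

\medskip
\noindent{\bf Theorem A} \ {\sl Let $X\subset\R^m$ be a non-empty compact real
algebraic set defined over $\Q$. There exist a torsion-free hyperbolic group
$\Gamma$, a union $\D^0$ of components of $\D(\Gamma)$, an integer $d$, and
continuous maps
$$s:X\longrightarrow\D^0,\qquad \pi:\D^0\longrightarrow X,\qquad
\pi\circ s={\rm id},$$
with the following property. For every $x\in X$, a neighbourhood of $s(x)$ in
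$\D(\Gamma)$ is real analytically isomorphic to $U\times\R^d$, where $U$ is a
neighbourhood of $x$ in $X$, and $\pi$ corresponds to the projection onto $U$.}

\medskip
\noindent{\bf Theorem B} \ {\sl In each of the following statements $\Gamma$ can
be chosen torsion-free.
\begin{enumerate}
\item For every real algebraic set $Y$ defined over $\Q$ and every $y\in Y$,
there is $d$ such that the analytic germ of $Y\times\R^d$ at $(y,0)$ is a germ of
some $\D(\Gamma)$.
\item Every finite connected simplicial complex is a retract of a component of
some $\D(\Gamma)$. In particular, every finitely presented group is a retract of
the fundamental group of such a component.
\item For every real algebraic number $\alpha$, there is a component of some
$\D(\Gamma)$ at all points of which the field
$\Q(\tr{\rm Ad}\,\rho(\Gamma))$ contains $\alpha$. For $\alpha=\sqrt[3]2$, no
group in this component is contained in a lattice of $\pu2$.
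\end{enumerate}}

Since $\Hom(\Gamma,\pu2)$ is itself a real algebraic set over $\Q$, the first
statement says that, up to smooth factors, being discrete, faithful and convex
cocompact puts no restriction on the singularity at a representation. The third
says that Brooks' theorem fails in $\ch2$. If torsion is allowed, Theorem A
passes to higher dimensions.

\medskip
\noindent{\bf Theorem C} \ {\sl Let $n\geq3$, and let $X$ and $\Gamma$ be as in
the construction proving Theorem A. There is a finite group $E$ such that $X$
embeds as a retract of a union of components of $\D_n(\Gamma\times E)$, and along
$X$ this space is locally homeomorphic to $X\times\R^{d'}$ for some $d'$.}

\medskip
Results of this type go back to Mn\"ev's theorem on line arrangements \cite{M},
see also Vakil \cite{V}. The closest earlier work is that of Kapovich and Millson
\cite{KM1}, \cite{KM2}, who proved universality for representation schemes of
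Artin groups and of $3$-manifold groups. Their singularities occur at
representations with relatively compact image, so they do not concern moduli of
discrete groups. Our statements are about real points, and we make no claim about
the scheme structure.

Like these authors, we encode $X$ by an arrangement of lines. The difficulty is
to impose the incidences by relations in a discrete group. We take the lines as
axes of generators of a Schottky group, and amalgamate this group with
$\C$-Fuchsian closed surface groups. By Toledo's theorem \cite{T} the surface
groups stay $\C$-Fuchsian under deformation, and this forces prescribed words to
have real trace. Real traces force quadruples of fixed points to be $\R$-plane,
and suitable $\R$-plane quadruples force three axes to be concurrent. The last
implication fails if all the axes fall into one totally real plane. A chain of
two-generator groups, which we call relays, prevents this on the whole component.
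Amalgams of $\R$-Fuchsian and $\C$-Fuchsian groups were used for other purposes
by Goldman, Kapovich and Leeb \cite{GKL}. The use of deep finite covers to make
an amalgam discrete follows Gitik \cite{Gi} and Baker and Cooper \cite{BC}, see
also \cite{DT}.

Section 1 fixes notation. Section 2 contains the configurations of geodesics and
the trace computations. Section 3 deals with the amalgams. Theorem A is proved in
Sections 4.1--4.3, Theorem B in Section 4.4, and Theorem C in Section 4.5.

\section{The complex hyperbolic plane and its discrete groups}

We refer to Goldman \cite{Go1} for background. We use the form
$\herm{Z,W}=z_1\bar w_3+z_2\bar w_2+z_3\bar w_1$ on $\C^3$, with standard basis
$e_1,e_2,e_3$, and write $G={\rm SU}(2,1)$. The curvature of $\ch2$ lies in
$[-1,-1/4]$. The negative real vectors define the totally real plane $P_0$, on
which $\so\subset G$ acts. Its images under $G$ are the {\sl $\R$-planes}. Each
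of them is a Klein model of the hyperbolic plane, inside a real projective plane.
The $\R$-planes through a point $o$ correspond to the Lagrangian planes of the
symplectic form $\im\herm{\,,\,}$ on $T_o\ch2$. Two distinct $\R$-planes are
disjoint, or meet in a point, or meet in a geodesic.

Two geodesics are {\sl coplanar} if they lie in one $\R$-plane. If their four
endpoints are distinct, this means that the endpoints form an $\R$-plane
quadruple. Such geodesics cross exactly when their endpoints separate each other
on the $\R$-circle. Hence crossing and disjointness persist along any path of
$\R$-plane quadruples.

A loxodromic element $g\in G$ is conjugate to a unique matrix
$${\rm diag}(\lambda\kappa,\ \kappa^{-2},\ \lambda^{-1}\kappa),\qquad
\lambda>1,\quad|\kappa|=1 .$$
We call $\kappa=\kappa(g)$ the {\sl phase} of $g$. It satisfies
$\kappa(g^{-1})=\kappa(g)^{-1}$. The map $g\mapsto(\lambda,\kappa)$ is an
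analytic submersion, and $g$ is determined by $\lambda$, $\kappa$ and its
oriented axis. The {\sl complex axis} of $g$ is the complex geodesic containing
the axis. It is the only complex geodesic invariant under $g$. If
$\kappa=e^{i\varphi}$, then
\begin{equation}\label{imtr}
\im\tr g=(\lambda+\lambda^{-1}-2\cos\varphi)\sin\varphi .
\end{equation}
So $\tr g$ is real if and only if $\kappa=\pm1$. We call $g$ a {\sl glide} if
$\kappa=-1$; then $\tr g<-1$. A glide with axis in $P_0$ belongs to $\so$, and a
loxodromic element of $\so$ is a glide if and only if it exchanges the two halves
of the real light cone. Therefore, {\sl a loxodromic product of an odd number of
glides with axes in one $\R$-plane is a glide.}

Let $g,g'$ be loxodromic elements with no common fixed point in $\partial\ch2$
and with different complex axes. They have no common eigenvector, and so, by
taking orthogonal complements, no common invariant plane. Thus they generate an
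irreducible group. Also, $\pu2$ acts freely and properly on the set of such
pairs, because it does so on quadruples of distinct boundary points which are not
on a chain. Consequently, near a representation whose image contains such a pair,
the space of conjugacy classes is a subset of an analytic manifold, namely a
quotient of an open set of tuples of generators. An {\sl analytic isomorphism}
between subsets of analytic manifolds is a homeomorphism which, like its inverse,
is locally the restriction of a real analytic map.

A representation $\rho$ in $\pu n$ or in $G$ is {\sl convex cocompact} if the
orbit map $\gamma\mapsto\rho(\gamma)o$ is a quasi-isometric embedding. For a
torsion-free group, $\rho$ is then discrete and faithful, all non-trivial
elements are loxodromic, and two elements with a common fixed point in
$\partial\ch2$ lie in a cyclic subgroup. We use the standard stability properties
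of these representations. They form an open set, and the quasi-isometry constants
are locally uniform. If $\rho_k\to\rho$ and $\gamma_k$ leaves every finite set,
then $\rho_k(\gamma_k)o$ accumulates only on the limit set of $\rho$.

\section{Arrangements, $\R$-plane quadruples, real traces}

\subsection{Arrangements of lines}

Let $X$ be as in Theorem A. After an integer translation, we may assume that all
coordinates are at least $1$ on $X$. The auxiliary variables in the next
proposition are a familiar device in proofs of Mn\"ev's theorem, compare
\cite{L}.

\begin{prop}\label{system}
There is a system in unknowns $v_0,\dots,v_p$, consisting of $v_0=1$ and of
equations $v_i+v_j=v_k$ and $v_iv_j=v_k$, whose real solution set is identified
with $X\times\R^{m+2}$ by a polynomial isomorphism over $\Q$. Moreover, there is
$y^0\in\R^{m+2}$ such that, for every $x\in X$, the solution corresponding to
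$(x,y^0)$ has pairwise distinct coordinates, all at least $1$.
\end{prop}

\begin{proof}
Write $X=\{f=0\}$ with $f$ an integer polynomial of degree $e\geq1$. Introduce
free variables $t_1,\dots,t_m,r,r'$, put $u_i=x_i+t_i$, and write
$$f(u-t)=\mu_1+\dots+\mu_k-\mu'_1-\dots-\mu'_l,$$
where the $\mu_a,\mu'_b$ are monic monomials in $u,t$, possibly repeated. Take
one unknown for each monic monomial of degree at most $e$, one for each sum
$r+\mu_1+\dots+\mu_a$ with $0\leq a\leq k$, and one for each sum
$r'+\mu'_1+\dots+\mu'_b$ with $0\leq b\leq l$. Define them successively from
$1,u_i,t_i,r,r'$ by products and sums. Add a last unknown $z$ and the equations
$$\Bigl(r+\sum\mu_a\Bigr)+r'=z,\qquad\Bigl(r'+\sum\mu'_b\Bigr)+r=z .$$
This proves the first statement.

Put $t_i=M^{(e+1)^i}$. The ratio of two distinct monomials is
$\prod t_i^{n_i}(1+x_i/t_i)^{n'_i}$, with $|n_i|\leq e$ and $(n,n')\neq0$. Let
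$M\to\infty$. If $n\neq0$, the ratio tends to $0$ or to $\infty$. If $n=0$, its
logarithm is asymptotic to $n'_ix_i/t_i$ for the least $i$ with $n'_i\neq0$. Both
estimates are uniform on $X$, so for large $M$ the monomials take distinct values
at each $x\in X$. Finally, take $r$ larger than all values of the monomials, and
$r'$ larger than all values of $r+\sum\mu_a$.
\end{proof}

We now apply von Staudt's construction. In the real projective plane with affine
coordinates $(\xi,\eta)$, consider the lines $m_1=\{\xi=0\}$, $m_2=\{\eta=0\}$,
the line at infinity $m_\infty$, and for each unknown $v$ the lines
$$\ell_1(v)=\{\xi=v\},\quad \ell_2(v)=\{\eta=v\},\quad
\ell_3(v)=\{\xi+\eta=v\},\quad \ell_4(v)=\{\eta=v\xi\}.$$
We call this the {\sl standard arrangement} of a solution, and
$m_1,m_2,m_\infty,\ell_3(v_0)$ its {\sl frame}. The following triples are
concurrent:
\begin{itemize}
\item[(I)] $(\ell_1(v),m_1,m_\infty)$, $(\ell_2(v),m_2,m_\infty)$,
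$(\ell_4(v),m_1,m_2)$, and, for $v\neq v_0$, $(\ell_3(v),\ell_3(v_0),m_\infty)$;
\item[(II)] $(\ell_1(v),\ell_3(v),m_2)$, $(\ell_2(v),\ell_3(v),m_1)$,
$(\ell_1(v_0),\ell_2(v),\ell_4(v))$;
\item[(III)] $(\ell_1(v_i),\ell_2(v_j),\ell_3(v_k))$ for each equation
$v_i+v_j=v_k$, and\\ $(\ell_1(v_i),\ell_4(v_j),\ell_2(v_k))$ for each equation
$v_iv_j=v_k$.
\end{itemize}

\begin{prop}\label{staudt}
Take pairwise distinct lines with the above labels. Suppose that no three lines
of the frame are concurrent, and that the triples {\rm(I)--(III)} are concurrent.
Then a unique projective transformation takes them to the standard arrangement of
a unique solution.
\end{prop}

\begin{proof}
A unique transformation normalizes the frame. By (I) and distinctness, each
$\ell_j(v)$ then has the standard form, with some finite parameter. By (II) the
four parameters attached to $v$ agree, and by (III) they satisfy the equations.
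\end{proof}

\subsection{$\R$-plane quadruples and concurrency}

The next proposition expresses concurrency by $\R$-plane conditions alone.

\begin{prop}\label{conc}
Let $P\neq Q$ be $\R$-planes, and let $a_1,a_2,a_3\subset P$ and
$c_1,c_2,c_3\subset Q$ be six distinct geodesics such that $a_j$ and $c_j$ are
coplanar and cross. Then $P\cap Q$ is a single point, and all six geodesics pass
through it.

Conversely, if $P\cap Q=\{o\}$, each geodesic of $P$ through $o$ is coplanar with
exactly one geodesic of $Q$ through $o$.
\end{prop}

\begin{proof}
The points $a_j\cap c_j$ lie in $P\cap Q$. Suppose that $P\cap Q$ is a geodesic
$b$, and choose $j$ with $a_j,c_j\neq b$. At $a_j\cap c_j$, the tangent vectors
of $a_j,b,c_j$ span the three-dimensional space $TP+TQ$, and they are pairwise
orthogonal for the symplectic form. This is impossible in dimension four.

For the converse, $T_oP$ and $T_oQ$ are transverse Lagrangian planes, so the
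symplectic form is a perfect pairing between them.
\end{proof}

We now place our arrangement in $P_0$, and add three geodesics $c_j$ for each
triple. All choices are made uniformly in $x\in X$.

Take the standard arrangement of $(x,y^0)$. Its lines are distinct. Their finite
intersection points stay in a bounded set, and no line has slope $-2$. So for
large $M$ the line $\ell^*=\{2\xi+\eta=-M\}$ contains no intersection point, for
any $x$. For small $\delta>0$, the interval $J\subset\ell^*$ given by
$-\delta<\eta<0$ meets no line of the arrangement, for any $x$. From now on we
use the affine chart in which $\ell^*$ is at infinity. In this chart the lines
have pairwise different directions, none of which is in $J$.

Through each of the six vertices of the frame draw an {\sl auxiliary} line, so
that these six lines are distinct and have one common direction, which belongs to
$J$. Each auxiliary line forms a concurrent triple with two lines of the frame.
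Let $\mathcal A$ be the set of labels of all the lines, and let $\mathcal T$
consist of these six triples and the triples (I)--(III). We write $a(x)$ for the
line with label $a$, and $o_T(x)$ for the common point of $T\in\mathcal T$.

Choose disjoint open intervals $J_T\subset J$, $T\in\mathcal T$, which miss the
auxiliary direction. Choose a Euclidean inner product $q_T$ on the chart such
that the direction orthogonal to any direction outside $J_T$ lies in $J_T$. One
can take $q_T=f_1^2+\delta f_2^2$, where $f_1,f_2$ are independent linear forms,
$\ker f_1\in J_T$, and $\delta>0$ is small. For $T=(a_1,a_2,a_3)$, let
$c_{T,j}(x)$ be the line through $o_T(x)$ which is $q_T$-orthogonal to $a_j(x)$.

Any two of the lines $a(x)$, $c_{T,j}(x)$ have different directions, unless both
are auxiliary. Take a disc containing all their finite intersection points for
all $x$, and identify it projectively with $P_0$. {\sl We obtain geodesics in
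$P_0$ with pairwise distinct endpoints, and the auxiliary geodesics are pairwise
disjoint.} Each line avoids some fixed direction, so we can orient it
continuously in $x$.

Finally, we move the $c_{T,j}$ out of $P_0$. On the tangent plane of $P_0$ at
$o=o_T(x)$, write $q_T(u,v)=\herm{Su,v}$, where $S$ is positive and self-adjoint.
Then
\begin{equation}\label{pair}
\im\herm{u+i\eps Su,\,v}=\eps\,q_T(u,v),\qquad u,v\in T_oP_0,\quad\eps\in\R.
\end{equation}
The plane $(1+i\eps S)T_oP_0$ is Lagrangian. It is tangent to an $\R$-plane
$Q_T(x,\eps)$, which for $\eps\neq0$ meets $P_0$ only at $o$. Let
$c_{T,j}(x,\eps)\subset Q_T(x,\eps)$ be the geodesic through $o$ whose direction
is the image under $1+i\eps S$ of that of $c_{T,j}(x)$. By (\ref{pair}), it is
coplanar with $a_j(x)$.

\subsection{Real traces}

An irreducible subgroup of $G$ with real traces is conjugate into $\so$, see
Cunha and Gusevskii \cite{CG3}. We need a variant involving only finitely many
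words, all of odd length.

\begin{prop}\label{real}
Let $H$ be a free group with a given finite basis. There is a finite set $W(H)$
of words of odd length, none a proper power, such that every irreducible
$\rho:H\to G$ with real traces on $W(H)$ is conjugate into $\so$.
\end{prop}

\begin{proof}
By Hilbert's basis theorem, finitely many of the polynomial equations
$\im\tr\rho(w)=0$, with $w$ odd, imply all the others. A root of an odd word is
odd, and the powers of an element of $G$ with real trace have real trace. So we
may replace these words by their maximal roots.

Let $\epsilon:H\to\{\pm1\}$ be the parity character. The semisimple
representations $\rho\oplus\epsilon\bar\rho$ and $\bar\rho\oplus\epsilon\rho$
have the same character, so they are isomorphic. Since $\rho$ and $\epsilon\rho$
have different determinants, $\rho\cong\bar\rho$. Thus an antilinear bijection
$\sigma$ commutes with $\rho(H)$. By Schur's lemma $\sigma^2$ is a scalar. This
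scalar is real since it commutes with $\sigma$, and its cube $\det\sigma^2$ is
positive. So we may assume that $\sigma^2=1$. The invariant Hermitian form
$\overline{\herm{\sigma Z,\sigma W}}$ is a multiple of $\herm{Z,W}$. The factor
is $\pm1$ because $\sigma^2=1$, and is positive by the signature. Hence the form
is real on the fixed space of $\sigma$, which is an invariant real form of
$\C^3$.
\end{proof}

\subsection{Relays}

A {\sl relay} is a free group with basis $g,h$. Put $w_k=g^kh$. We call a convex
cocompact representation of it in $G$ {\sl admissible} if $g$, $w_0$ and $w_2$
are mapped to glides.

\begin{prop}\label{relay1}
Let $\rho$ be admissible, and let $\rho(g)$ and $\rho(h)$ have different complex
axes. If one of $\rho(w_{-2})$, $\rho(w_4)$ has real trace, then both do, and
$\kappa(\rho(w_1))=1$.
\end{prop}

\begin{proof}
Conjugate so that $\rho(g)={\rm diag}(\nu,1,\nu^{-1})$ with $\nu<-1$. Let
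$\rho(h)=(h_{ij})$ have diagonal entries $\alpha,\beta,\gamma$. Then
$$\tr\rho(w_k)=\alpha\nu^k+\beta+\gamma\nu^{-k}.$$
This is real for three values of $k$, so $\alpha,\beta,\gamma$ are real, and so
are all these traces.

The middle entry of $\rho(h)^{-1}$ equals both $\bar\beta$ and
$\alpha\gamma-h_{13}h_{31}$. Hence $q=h_{13}h_{31}=\alpha\gamma-\beta$ is real.
We have $h_{31}\neq0$, since otherwise the null vector $\rho(h)e_1$ would be a
multiple of $e_1$. Write $h_{31}=re^{i\varphi}$ and $h_{13}=(q/r)e^{-i\varphi}$.
The first and third columns are null and have Hermitian product $1$, that is,
$$|h_{21}|^2=-2\alpha\re h_{31},\quad|h_{23}|^2=-2\gamma\re h_{13},\quad
h_{21}\bar h_{23}=1-\alpha\gamma-qe^{2i\varphi}.$$
Thus $|1-\alpha\gamma-qe^{2i\varphi}|^2=4\alpha\gamma q\cos^2\varphi$. (This is
the Gram determinant relation of \cite{CG1} for the vectors
$e_1,e_3,\rho(h)e_1,\rho(h)e_3$.) The left side equals
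$(1-\beta)^2-4q(1-\alpha\gamma)\cos^2\varphi$, so
$$(1-\beta)^2=4q\cos^2\varphi .$$
If $\cos\varphi=0$, then $h_{21}=h_{23}=0$ and $\rho(h)$ preserves the complex
axis of $\rho(g)$, which is excluded. Hence $q\geq0$ and $(1-\beta)^2\leq4q$,
that is, $(1+\beta)^2\leq4\alpha\gamma$. It follows that
$$|1+\beta|\leq|\alpha\nu^k+\gamma\nu^{-k}|\quad\hbox{for all }k.$$
As $\tr\rho(w_0)+1<0$, we must have $\alpha,\gamma\leq0$. Then
$\tr\rho(w_1)+1\geq0$. So $\rho(w_1)$ has real trace and is not a glide.
\end{proof}

\begin{prop}\label{relay2}
Let $\rho^0$ be an admissible representation with values in $\so$. Near $\rho^0$
the admissible representations form an analytic manifold. It contains an analytic
curve $\rho^\theta$ through $\rho^0$ along which the phases of $w_{-2}$, $w_1$,
$w_4$ have non-zero derivatives at $\theta=0$.
\end{prop}

\begin{proof}
Glides form an analytic manifold and can be diagonalized analytically, so we keep
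the normalization above. We claim that
$\rho(h)\mapsto\im(\alpha,\beta,\gamma)$ is a submersion $G\to\R^3$ at
$\rho^0(h)=(h_{ij})$. The first and third columns of this matrix are real null
vectors proportional to neither $e_1$ nor $e_3$, so their entries are non-zero.

Let $\dagger$ denote the adjoint for the real form, so that
$(M^\dagger)_{ij}=M_{4-j,4-i}$. The matrices $i\rho^0(h)S$, with $S=S^\dagger$
real and traceless, are tangent to $G$. If the claim fails, there is a non-zero
real $D={\rm diag}(d_1,d_2,d_3)$ such that $M=D\rho^0(h)$ satisfies $\tr(MS)=0$
for all these $S$. Then $M+M^\dagger$ is scalar. Its entries in positions
$(1,3)$, $(3,1)$, $(2,1)$ are $2d_1h_{13}$, $2d_3h_{31}$,
$d_2h_{21}+d_3h_{32}$. Hence $D=0$, a contradiction.

It follows that the equations $\im\tr\rho(w_0)=\im\tr\rho(w_2)=0$ define a
manifold. Keep $\rho(g)$ fixed, and choose a curve with
$\im(\alpha,\beta,\gamma)=\theta\,(\nu^{-1},-\nu-\nu^{-1},\nu)$. Along it,
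$$\im\tr\rho^\theta(w_k)=\theta\,(\nu^{k-1}+\nu^{1-k}-\nu-\nu^{-1}).$$
The coefficient vanishes for $k=0,2$ and does not vanish for $k=-2,1,4$. We
conclude by (\ref{imtr}).
\end{proof}

\section{Amalgams with $\C$-Fuchsian surface groups}

\subsection{The relations imposed by a closed surface}

Let $F_1,F_2,\dots$ be finitely many free groups of finite rank. In each $F_i$
let a finite set of at least two {\sl marked} elements be given. We require that
they generate pairwise non-conjugate maximal cyclic subgroups of $F_i$. Let the
set of all marked elements be partitioned into {\sl blocks}.

For a block $B$, let $S_B$ be a compact connected oriented surface of positive
genus with oriented boundary curves $\gamma_w$, $w\in B$, and let $\Sigma_B$ be
its double. Form the graph of groups with vertex groups $F_i$ and
$\pi_1\Sigma_B$, and with one edge for each marked $w$, which identifies $w$ with
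$\gamma_w$. We assume that the graph is connected. The fundamental group $\Gamma$
of this graph of groups is torsion-free.

We say that representations $\rho$ of the groups $F_i$ in $G$, loxodromic on the
marked elements, satisfy the {\sl block relations} if
\begin{equation}\label{block}
\prod_{w\in B}\bigl(-\kappa(\rho(w))\bigr)=1\qquad\hbox{for every block }B.
\end{equation}
For a block $\{w\}$ this says that $\rho(w)$ is a glide. For a block
$\{w,w'^{-1}\}$ it says that $\rho(w)$ and $\rho(w')$ have the same phase.

A representation of a closed surface group is {\sl $\C$-Fuchsian} if it preserves
a complex geodesic and acts on it faithfully and discretely. Toledo \cite{T}
proved that these are exactly the representations whose Toledo invariant has
maximal absolute value. This invariant is locally constant. So {\sl the
$\C$-Fuchsian representations form a union of components of the representation
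variety.}

Up to conjugation, a $\C$-Fuchsian representation of $\pi_1\Sigma_B$ in $G$ has
the form
\begin{equation}\label{cf}
\sigma=\chi\psi\oplus\chi^{-2}\quad\hbox{on}\quad(\C e_1+\C e_3)\oplus\C e_2,
\end{equation}
where $\psi$ is a lift to ${\rm SU}(1,1)$ of a Fuchsian representation and $\chi$
is a unitary character. In particular, these representations form an analytic
manifold.

\begin{prop}\label{surface}
For $\sigma$ as in {\rm(\ref{cf})}, we have
$\prod_{w\in B}(-\kappa(\sigma(\gamma_w)))=1$. The map
$\sigma\mapsto\bigl((\lambda,\kappa)(\sigma(\gamma_w))\bigr)_{w\in B}$ is a
submersion to the manifold defined by this relation.
\end{prop}

\begin{proof}
We have $\kappa(\sigma(\gamma))=\chi(\gamma)\,{\rm sign}\tr\psi(\gamma)$. For a
hyperbolic pair of pants, the product of the three boundary traces of any lift is
negative, see \cite{Go2}. Cut $S_B$ into pairs of pants. Their number has the
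parity of $|B|$, and each interior curve is counted twice. Hence
$\prod{\rm sign}\tr\psi(\gamma_w)=(-1)^{|B|}$. Also $\prod\chi(\gamma_w)=1$,
since the curves bound $S_B$.

The lengths of the $\gamma_w$ are part of a system of Fenchel--Nielsen
coordinates on $\Sigma_B$. Any $|B|-1$ of these curves are part of a basis of
$H_1(\Sigma_B,\mathbb Z)$. This gives the second statement.
\end{proof}

Let $\mathcal F$ be the set of tuples of conjugacy classes of convex cocompact
representations $F_i\to G$ which satisfy the block relations.

\begin{prop}\label{restrict}
Let $\rho:\Gamma\to G$ be convex cocompact, and $\C$-Fuchsian on each
$\pi_1\Sigma_B$. Then:
\begin{enumerate}
\item[(a)] the restrictions of $\rho$ to the groups $F_i$ define a point of
$\mathcal F$;
\item[(b)] distinct marked elements of one group $F_i$ have different complex
axes;
\item[(c)] near $[\rho]$, the space $\D(\Gamma)$ is analytically isomorphic to
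$\mathcal F\times\R^k$, with restriction corresponding to the projection. The
number $k$ does not depend on $\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (a) follows from Proposition \ref{surface}.

If marked elements $w\neq w'$ of $F_i$ had the same complex axis $L$, the two
adjacent surface groups would both act cocompactly on $L$. Since $\rho(\Gamma)$
is discrete, both would have finite index in the stabilizer of $L$. But the
Bass--Serre tree shows that their intersection is $\herm w\cap\herm{w'}=1$. This
proves (b).

Representations in $\pu2$ close to $\rho$ have unique lifts to $G$ close to
$\rho$. They are convex cocompact, and $\C$-Fuchsian on the surface groups. Up to
conjugation, such a representation is given by representations $\rho_i$,
$\sigma_B$ of the vertex groups and elements $t_w\in\pu2$ with
$\rho_i(w)=t_w\sigma_B(\gamma_w)t_w^{-1}$, modulo independent conjugations at all
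the vertices. By (b) and Section 1, we can remove the freedom at $F_i$ by
requiring $\rho_i$ to lie in an analytic slice. We remove the freedom at
$\Sigma_B$ by requiring $t_w=1$ for one chosen $w\in B$.

Let $\mathcal E_B$ be the manifold of the tuples $(\sigma_B,(t_w)_{w\in B})$ so
normalized. Let $\mathcal Z_B$ be the manifold of $B$-tuples of loxodromic
elements satisfying the block relation. By Proposition \ref{surface}, the map
$\mathcal E_B\to\mathcal Z_B$ given by $(t_w\sigma_B(\gamma_w)t_w^{-1})_{w\in B}$
is a submersion. Near $[\rho]$, the space $\D(\Gamma)$ is the fibre product of
$\mathcal F$ and $\prod\mathcal E_B$ over $\prod\mathcal Z_B$. This proves (c).
\end{proof}

\subsection{A combination theorem}

Let $F$ be one of the groups $F_i$, and let $\rho:F\to G$ be convex cocompact. A
{\sl marked axis} is the axis of the image of a conjugate of a marked element.
Marked axes may cross each other. A {\sl normal segment} at a marked axis
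$\alpha$ is a segment $[p,q]$, possibly degenerate, which starts at $p\in\alpha$,
is orthogonal to $\alpha$, and lies in the complex geodesic containing $\alpha$.

The {\sl defect} of a path is its length minus the distance between its ends. We
say that $\rho$ is {\sl $K$-spread} if the path $[q,p]\cup[p,p']\cup[p',q']$ has
defect at most $K$ whenever $[p,q]$ and $[p',q']$ are normal segments at
different marked axes.

\begin{prop}\label{spread}
Let $\mathcal K$ be a compact set of convex cocompact representations $F\to\so$.
There is $K$ such that all representations in some neighbourhood of $\mathcal K$
in $\Hom(F,G)$ are $K$-spread.
\end{prop}

\begin{proof}
Otherwise there are $\rho_k\to\rho\in\mathcal K$ and normal segments $[p_k,q_k]$,
$[p'_k,q'_k]$ at marked axes $\alpha_k\neq\alpha'_k$ for which the defect tends
to infinity. Prolonging the segments does not decrease the defect, so we may
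assume them non-degenerate. We pass to subsequences freely. After translating by
$\rho_k(F)$, we may assume that $\alpha_k$ is the axis of a fixed marked element
and that $p_k$ converges to a point of $P_0$. The rays prolonging $[p_k,q_k]$
converge to a ray orthogonal to $P_0$, because the limit direction is $\pm i$
times the direction of the limit axis.

Suppose that $d(p_k,p'_k)$ is bounded. As the quasi-isometry constants are
uniform, $\alpha'_k$ is also the axis of a fixed element of $F$, and the two
limit axes are different. So the two limit rays are different, and both are
orthogonal to $P_0$. In negative curvature such rays have different endpoints.
Hence the Gromov products of $q_k$ and $q'_k$ at $p_k$ are bounded, and so is the
defect.

Suppose that $d(p_k,p'_k)\to\infty$. Then $p'_k$ converges to a limit point of
$\rho$, which lies in $\partial P_0$. So the angle of the path at $p_k$ tends to
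$\pi/2$. By symmetry, the same holds at $p'_k$. In curvature at most $-1/4$, a
path of three segments with a sufficiently long middle segment and with both
angles at least $\pi/3$ has uniformly bounded defect. In both cases we have a
contradiction.
\end{proof}

\begin{theorem}\label{comb}
Let $\rho_{i,x}:F_i\to G$, $x\in X$, be continuous families of $K$-spread convex
cocompact representations satisfying the block relations. Assume that each family
is homotopic, through convex cocompact families, to a family with values in
$\so$. Then the surfaces $S_B$ can be chosen so that there is a continuous family
of convex cocompact representations $\rho_x:\Gamma\to G$ which are $\C$-Fuchsian
on each $\pi_1\Sigma_B$ and conjugate to $\rho_{i,x}$ on each $F_i$.
\end{theorem}

\begin{proof}
Increase $K$ so that it also bounds the defect of any two segments meeting at a
right angle. By the local-to-global principle for quasi-geodesics
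\cite[Chapter 3]{CDP}, there are $R,C\geq1$ with the following property. If all
subpaths of length at most $R$ of a path in $\ch2$ have defect at most $K$, then
the length of the path is at most $C$ times the distance between its ends, plus
$C$.

\smallskip
{\sl The surfaces.} The translation lengths of the marked elements lie in a
compact interval $I\subset(0,\infty)$. On a closed surface of genus two, take a
non-separating simple curve $\gamma$ and a continuous family of hyperbolic
metrics, indexed by $l\in I$, in which $\gamma$ has length $l$. These metrics are
uniformly bi-Lipschitz. So only finitely many double cosets
$\herm\gamma f\herm\gamma$, $f\notin\herm\gamma$, move the axis of $\gamma$ to a
geodesic within distance $2R$ of it in one of the metrics. Cyclic subgroups of
surface groups are separable \cite{S}, so a subgroup of finite index contains
$\gamma$ and misses these double cosets. In the corresponding cover, $\gamma$
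lifts to a non-separating curve of length $l$ with an embedded collar of width
$R$, for all $l\in I$. Cut the cover along this curve.

For a block $B$, take a surface of genus one with $|B|$ boundary curves, and glue
to each of them one boundary curve of a copy of the cut surface. This is $S_B$.
By means of Fenchel--Nielsen coordinates we obtain hyperbolic metrics on the
double $\Sigma_B$, continuous in $x$, such that the length of $\gamma_w$ is the
translation length of $\rho_{i,x}(w)$. Moreover, distinct lifts of the curves
$\gamma_w$, $w\in B$, to the universal cover are at distance at least $2R$.

\smallskip
{\sl The representations.} Teichm\"uller space is contractible, so we can choose
lifts $\psi_x$ of the holonomies continuously in $x$. By the block relations and
the proof of Proposition \ref{surface}, there are characters $\chi_x$, continuous
in $x$, such that the representation $\sigma_{B,x}$ given by (\ref{cf}) maps each
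$\gamma_w$ to a conjugate of $\rho_{i,x}(w)$.

The conjugating elements can also be chosen continuously. Indeed, $G$ is a
principal bundle over the space of oriented geodesics. Its structure group is the
diagonal subgroup, which is connected. The bundle is therefore trivial over the
set of oriented geodesics of $P_0$, and over that of a complex geodesic, since
both sets are annuli. By the homotopy assumption, both families of axes lift to
maps $X\to G$. This gives the conjugating elements, and so the family $\rho_x$.

\smallskip
{\sl Convex cocompactness.} Fix $x$, and a point $o$ on a marked axis of
$\rho_x|F_1$. Let $v_0$ be the vertex of the Bass--Serre tree fixed by $F_1$.
Each edge of the tree determines the axis of its stabilizer, and different edges
at one vertex have different axes. For $\gamma\in\Gamma$, let
$$v_0,\ u_1,\ v_1,\ \dots,\ u_k,\ v_k=\gamma v_0$$
be the geodesic in the tree. The stabilizer of $u_j$ is a surface group acting on
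a complex geodesic $L_j$. Let $\beta_j\subset L_j$ be the common perpendicular
from the axis of the edge $v_{j-1}u_j$ to the axis of the edge $u_jv_j$. It has
length at least $2R$, and it is a normal segment at both of its ends. Join
$o,\beta_1,\dots,\beta_k,\rho_x(\gamma)o$ in this order by geodesic segments
$\tau_0,\dots,\tau_k$, and let $l$ be the length of the resulting path.

A subpath of length at most $R$ lies in some $\beta_j\tau_j\beta_{j+1}$, or in
$\tau_0\beta_1$, or in $\beta_k\tau_k$ (for $k=0$ the path is a geodesic). The
first of these has defect at most $K$, because the stabilizer of $v_j$ is
$K$-spread. So do the other two, either for the same reason or because they have
a right angle. Passing to a subpath does not increase the defect. Hence
$l\leq C\,d(o,\rho_x(\gamma)o)+C$.

Form a compact space from the convex cores of the groups $\rho_{i,x}(F_i)$ and
the surfaces $\Sigma_B$, by joining the closed geodesics $w$ and $\gamma_w$ with
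a flat cylinder of width $1$, for each marked $w$. Its fundamental group is
$\Gamma$. Our path lifts to a path of length $l+2k\leq2l$ from $o$ to $\gamma o$
in the universal cover. By the \v Svarc--Milnor lemma, the word length of
$\gamma$ is bounded by an affine function of $l$, and so by an affine function of
$d(o,\rho_x(\gamma)o)$. Thus $\rho_x$ is convex cocompact.
\end{proof}

\section{The moduli space}

\subsection{The group $\Gamma$ and the map $s$}

Let $F$ be the free group on the letters $A_a$, $a\in\mathcal A$, and $C_{T,j}$,
$T\in\mathcal T$, $j=1,2,3$. For $T=(a_1,a_2,a_3)$ put
$$H_0=\herm{A_a:a\in\mathcal A},\qquad H_T=\herm{C_{T,1},C_{T,2},C_{T,3}},\qquad
H_{T,j}=\herm{A_{a_j},C_{T,j}},$$
$$u_T=A_{a_1}A_{a_2}C_{T,1}.$$
We call $H_0$, $H_T$, $H_{T,j}$ the {\sl planar} subgroups.

For $x\in X$ and $\eps=(\eps_T)_{T\in\mathcal T}$, define
$\rho_{x,\eps}:F\to G$ by sending $A_a$ and $C_{T,j}$ to the glides with oriented
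axes $a(x)$ and $c_{T,j}(x,\eps_T)$, and with one common value of $\lambda$. For
$\eps=0$ the image lies in $\so$, and the fixed points of the generators are
distinct. By the ping-pong lemma and the compactness of $X$, all $\rho_{x,0}$ are
convex cocompact if $\lambda$ is large.

\begin{prop}\label{deriv}
If $\lambda$ is large, then for all $x$ and $T$ the phase of $\rho_{x,\eps}(u_T)$
has non-zero derivative with respect to $\eps_T$ at $\eps=0$.
\end{prop}

\begin{proof}
Let $O$ be a lift of $o_T(x)$ with $\herm{O,O}=-1$, and let
$a_1,a_2,c\in O^\perp$ be unit vectors representing the directions of the three
axes. The glide with direction $u$ has fixed points $O\pm u$. Divided by
$-\lambda$, it tends to the projector
$Z\mapsto-\frac12\herm{Z,O-u}(O+u)$ as $\lambda\to\infty$. Hence
$$-\lambda^{-3}\tr\rho_{x,\eps}(u_T)\longrightarrow
\tfrac18\,(1+\herm{a_2,a_1})(1+\herm{c,a_2})(1+\herm{a_1,c}).$$
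The left side is a polynomial in $\lambda^{-1}$, so the convergence is uniform in
$x$, together with the derivative in $\eps_T$. The first and third factors are
real and positive. The direction of $c_{T,1}(x)$ is not $q_T$-orthogonal to
$a_2$. So by (\ref{pair}) the imaginary part of the second factor has non-zero
derivative at $\eps_T=0$. Now apply (\ref{imtr}).
\end{proof}

Fix such a $\lambda$. Consider the generators of $F$ and the elements of the sets
$W(H)$ of Proposition \ref{real}, for all planar subgroups $H$. Mark one of them
in each class up to conjugacy and inversion, and make each of these a block by
itself. Mark also the elements $u_T$, which are not conjugate into any planar
subgroup. Under $\rho_{x,\eps}$ the generators of a planar subgroup are glides
with axes in one $\R$-plane. So for small $\eps$ all the one-element block
relations hold.

Let $N$ be a large odd number. For each $T$ take $N$ relays, and denote their
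elements by $g^{(j)}$ and $w_k^{(j)}$, $1\leq j\leq N$. We mark the elements in
the following list, and group them into the blocks shown:
\begin{itemize}
\item[(i)] $\{g^{(j)}\}$, $\{w_0^{(j)}\}$, $\{w_2^{(j)}\}$, for $1\leq j\leq N$;
\item[(ii)] $\{u_T,\,(w_{-2}^{(1)})^{-1}\}$;
\item[(iii)] $\{w_k^{(j)},\,(w_k^{(j+1)})^{-1}\}$ for $1\leq j<N$, where $k=4$ if
$j$ is odd and $k=-2$ if $j$ is even;
\item[(iv)] $\{w_1^{(1)},\dots,w_1^{(N)}\}$.
\end{itemize}
The group $F$ and the relays, with these blocks, satisfy the assumptions of
Section 3.1.

Fix a Schottky representation $\rho^0$ of the relay in $\so$ which sends $g$ and
$h$ to glides. It is admissible. Under $\rho^0$ the phase of $w_1$ is $1$, and
the phases of $w_{-2}$ and $w_4$ are $-1$. By Proposition \ref{relay2} there are
non-zero numbers $\theta_N\to0$ with
$$\kappa(\rho^{\theta_N}(w_1))=e^{i\pi/N}.$$
Give every relay the representation $\rho^{\theta_N}$. The relations (i) and
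(iii) hold, and so does (iv), since $N$ is odd. The phase of
$\rho^{\theta_N}(w_{-2})$ is close to $-1$ and different from $-1$. By
Proposition \ref{deriv}, for large $N$ the relation (ii) has a unique small
solution $\eps_T=\eps_T(x)$. This solution is non-zero, is continuous in $x$, and
tends to $0$ uniformly as $N\to\infty$.

Apply Proposition \ref{spread} to $\{\rho_{x,0}:x\in X\}$ and to $\{\rho^0\}$.
The resulting neighbourhoods do not depend on $N$. So for large $N$ the
hypotheses of Theorem \ref{comb} are satisfied; the homotopies are obtained by
letting $\eps$ and $\theta$ go to $0$. We fix such an $N$, also so large that the
conclusions of Propositions \ref{relay2} and \ref{deriv} persist at $\theta_N$
and at $\eps(x)$. Theorem \ref{comb} gives a group $\Gamma$ and convex cocompact
representations $\rho_x:\Gamma\to G$. In particular, $\Gamma$ is hyperbolic. We
put $s(x)=[\rho_x]$, and we let $\D^0$ be the union of the components of
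$\D(\Gamma)$ which meet $s(X)$.

\subsection{The retraction $\pi$}

The convex cocompact representations form an open subset of a real algebraic set,
and $\pu2$ is connected. So every point of $\D^0$ is joined to some $\rho_x$ by a
path of convex cocompact representations. Lift this path to $G$, and let $\rho$
be any point of it. By Toledo's theorem, Proposition \ref{restrict} applies to
$\rho$.

By part (b) of that proposition, $\rho$ is irreducible on each planar subgroup.
By the block relations and Proposition \ref{real}, each planar subgroup is
conjugate into $\so$. So the axes of the $\rho(A_a)$ lie in an $\R$-plane $P$,
the axes of the $\rho(C_{T,j})$ lie in an $\R$-plane $Q_T$, and the axes of
$\rho(A_{a_j})$ and $\rho(C_{T,j})$ are coplanar. The endpoints of all these axes
stay distinct along the path. Hence the axes of $\rho(A_{a_j})$ and
$\rho(C_{T,j})$ still cross, and the six auxiliary axes are still pairwise
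disjoint.

\begin{prop}\label{nondeg}
We have $P\neq Q_T$ for every $T$.
\end{prop}

\begin{proof}
Suppose that $P=Q_T$. Then $\rho(u_T)$ is a glide, and by (ii) the trace of
$\rho(w_{-2}^{(1)})$ is real. By (i) and Proposition \ref{restrict}(b),
Proposition \ref{relay1} applies to each relay attached to $T$. Using (iii) and
induction on $j$, we get $\kappa(\rho(w_1^{(j)}))=1$ for all $j$. The relation
(iv) then reads $(-1)^N=1$, which is false.
\end{proof}

By Proposition \ref{conc}, for each $T\in\mathcal T$ the three corresponding axes
in $P$ pass through one point of $P$. In particular, the six vertices of the
frame lie on six disjoint geodesics of $P$. So they are distinct, and no three
lines of the frame are concurrent. Proposition \ref{staudt} now gives a solution
of our system, that is, a point of $X\times\R^{m+2}$. We define $\pi([\rho])$ to
be its first component. It depends only on the congruence class of the
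configuration of axes, and does so continuously. By construction,
$\pi(s(x))=x$.

\subsection{The local structure}

Let $\mathcal M$ be the set of conjugacy classes of representations $F\to G$
which satisfy the one-element block relations of $F$. We describe $\mathcal M$
near the class of $\rho_{x,\eps(x)}$.

Nearby representations are convex cocompact, and irreducible on the planar
subgroups. So those in $\mathcal M$ have planes $P$ and $Q_T$ as above. By
continuity $P\neq Q_T$, the required axes cross, and the frame is in general
position. Normalize $P=P_0$. By Propositions \ref{conc} and \ref{staudt}, the
class determines, and is determined by, the following data:
\begin{itemize}
\item a point of $X\times\R^{m+2}$;
\item the projective transformation placing the standard arrangement in the plane
of $P_0$, modulo $\so$;
\item the directions of the six auxiliary lines at the vertices of the frame;
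\item for each $T$, the Lagrangian plane tangent to $Q_T$ at the common point of
$T$;
\item the numbers $\lambda$ of the generators.
\end{itemize}
Conversely, take any nearby values of these data. The second part of Proposition
\ref{conc} determines the axes of the $C_{T,j}$. We obtain a representation in
which each planar subgroup is generated by glides with axes in one $\R$-plane,
and such a representation belongs to $\mathcal M$.

In both directions the correspondence consists of taking simple eigenvalues and
eigenvectors, normalizing frames, and solving non-degenerate linear equations. So
it is given by analytic formulae, defined on neighbourhoods in the ambient
manifolds. Hence $\mathcal M$ is locally analytically isomorphic to
$X\times\R^{k_1}$, and the projection to $X$ is given by the rule which defines
$\pi$. The curves obtained by varying $\eps_T$ in $\rho_{x,\eps}$ lie in a fibre
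of this projection.

By Proposition \ref{relay2} and Section 1, the classes of admissible
representations of a relay form an analytic manifold $\mathcal R$ near
$\rho^{\theta_N}$. Thus $\mathcal F$ is locally the subset of
$X\times\R^{k_1}\times\mathcal R^{N|\mathcal T|}$ defined by (ii), (iii) and
(iv). For each $T$ these are $N+1$ real equations. Consider their derivatives in
the $N+1$ directions given by $\eps_T$ and by the parameters
$\theta^{(1)},\dots,\theta^{(N)}$ of the curves $\rho^\theta$ in the relays
attached to $T$. These directions do not affect the equations of the other
triples.

Take a vector in the kernel of this square matrix. By (iii) its
$\theta$-components are all equal, by (iv) they vanish, and then by (ii) its
$\eps_T$-component vanishes. So the matrix is invertible. By the analytic
implicit function theorem, with the coordinates of $\R^m\supset X$ among the
parameters, $\mathcal F$ is locally isomorphic to $X\times\R^{k_2}$, compatibly
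with the projections to $X$. The number $k_2$ does not depend on $x$. Proposition
\ref{restrict}(c) now completes the proof of Theorem A.

\subsection{Singularities, topology and trace fields}

We prove the three statements of Theorem B.

\smallskip
1. The image of $Y$ under inverse stereographic projection, together with the
pole, is a compact real algebraic set defined over $\Q$. Away from the pole it is
analytically isomorphic to $Y$. Apply Theorem A to it.

\smallskip
2. Embed the complex $K$ in some $\R^m$, and let $U$ be a bounded open
neighbourhood which retracts onto $K$. There is a polynomial $f$ with rational
coefficients which is positive on $K$ and negative outside $U$. To find it,
approximate a suitable continuous function on a large ball $|x|\leq2M$, where
$U\subset\{|x|<M/2\}$, and subtract a high power of $|x|^2/M^2$. The set
$X=\{(x,y):y^2=f(x)\}$ is compact. The map $x\mapsto(x,\sqrt{f(x)})$ embeds $K$
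in $X$ as a retract. By Theorem A, $K$ is a retract of the component of
$\D(\Gamma)$ containing $s(K)$.

\smallskip
3. This is a consequence of the following proposition.

\begin{prop}
For $[\rho]\in\D^0$, the coordinates of $\pi([\rho])$ belong to the field
$k=\Q(\tr{\rm Ad}\,\rho(\Gamma))$.
\end{prop}

\begin{proof}
We may assume that $\rho(H_0)\subset\so$. If $g\in\rho(H_0)$ has trace $\tau$,
then $\tr{\rm Ad}\,g=\tau^2-1$ and $\tr g^2=\tau^2-2\tau$. So $\tau^2$ and
$(\tau^2-2\tau)^2$ belong to $k$, and hence $\tau\in k$.

Put $M_a=\rho(A_a)-\rho(A_a)^{-1}\in\mathfrak{so}(2,1)$. Under the usual
identification of $\mathfrak{so}(2,1)$ with $\R^{2,1}$, this is a non-zero polar
vector of the axis of $\rho(A_a)$. The numbers $[a,b,c]=\tr(M_aM_bM_c)$ belong to
$k$, and are a fixed non-zero multiple of the determinants of the triples of
polar vectors. Therefore, for each unknown $v$, the cross-ratio
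$$v=\frac{[m_1,\ell_1(v),m_2]\ [m_\infty,\ell_1(v_0),m_2]}
{[m_1,\ell_1(v_0),m_2]\ [m_\infty,\ell_1(v),m_2]}$$
belongs to $k$. So do the coordinates $x_i=u_i-t_i$.
\end{proof}

Let $X$ be the set of real roots of the minimal polynomial of $\alpha$. On the
component of $s(\alpha)$ the map $\pi$ is constant, so $\alpha\in k$ there. The
adjoint trace field of any lattice in ${\rm SU}(n,1)$, $n\geq2$, is a totally
real number field \cite[Theorem 1.5]{BFMS}. Such a field cannot contain
$\sqrt[3]2$. This proves Theorem B.

\subsection{The moduli space in complex hyperbolic $n$-space}

We prove Theorem C. Let $E\subset{\rm U}(n-2)$ be the group of signed permutation
matrices. It acts irreducibly and non-trivially on $\C^{n-2}$. We let it act on
$\C^{n,1}=\C^{2,1}\oplus\C^{n-2}$, trivially on the first summand. In this
representation the trivial character has multiplicity three, and every other
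one-dimensional character has multiplicity at most one. So an element which
commutes with $E$ projectively commutes with it linearly. By Schur's lemma, the
centralizer of $E$ in $\pu n$ is
${\rm P}({\rm U}(2,1)\times{\rm U}(1))\cong{\rm U}(2,1)$.

Representations of finite groups are locally rigid. Hence the classes whose
restriction to $E$ is conjugate to the given one form an open and closed subset
of $\D_n(\Gamma\times E)$. This subset is homeomorphic to the space of conjugacy
classes of convex cocompact representations $\Gamma\to{\rm U}(2,1)$. Let $\D'$ be
the preimage of $\D^0$ in it. The representations $\rho_x$ take values in
$G\subset{\rm U}(2,1)$, so they embed $X$ in $\D'$, and $\pi$ induces a
retraction.

Finally, projectivization and the determinant define a finite covering
${\rm U}(2,1)\to\pu2\times{\rm U}(1)$. Thus $\D'$ is locally homeomorphic to
$\D^0\times\Hom(\Gamma,{\rm U}(1))$. The second factor is a compact Lie group,
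and Theorem C follows from Theorem A.

\end{document}
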